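\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jd}{\langle\partial\rangle}
\newcommand{\sj}{\mathsf j}
\newcommand{\sg}{\mathsf g}
\newcommand{\sk}{\mathsf k}
\title{\normalsize\MakeUppercase{A sharp criterion for global existence for the Boussinesq equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

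\begin{abstract}
We determine which real data in $H^{-1/2}(\R)\times H^{-3/2}(\R)$ generate global solutions of the quadratic good Boussinesq equation. The solution exists for all real times if and only if the third-order Lax operator of the datum, shifted by some real constant, is disconjugate. All other solutions blow up in finite time, and all global solutions are bounded. No condition of size, energy, decay, or symmetry is imposed. For zero initial velocity, the criterion is a lower bound for a Schr\"odinger operator. The proof uses oscillation theory for the heat equation in the Lax pair, together with a virial identity for conserved energies whose frequency scale follows the solution.
\end{abstract}

\section{Introduction}
This paper concerns the lifespan of real solutions of the good Boussinesq equation
\[
u_{tt}-u_{xx}+u_{xxxx}+(u^2)_{xx}=0
\]
on the line, written as the system
\begin{equation}\label{eq:B}
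u_t=\partial_xv,\qquad v_t=\partial_x(u-u_{xx}-u^2),\qquad (u,v)|_{t=0}=U_0=(u_0,v_0).
\end{equation}
Let $X^s$ be the real space $H^s(\R)\times H^{s-1}(\R)$. We take data of arbitrary size in the endpoint space $X=X^{-1/2}$. For smooth $U=(u,v)$, the system is the Lax equation $\partial_tL_U=[\mathcal P,L_U]$, where
\begin{equation}\label{eq:Lax}
\begin{gathered}
L_U=\partial_x^3+\mathfrak a\partial_x+\tfrac12\mathfrak a'+\mathfrak b,\qquad
\mathcal P=\sqrt3\bigl(\partial_x^2+\tfrac23\mathfrak a\bigr),\\
\mathfrak a=\tfrac12u-\tfrac14,\qquad \mathfrak b=\tfrac1{4\sqrt3}v.
\end{gathered}
\end{equation}

\subsection{Earlier results}
Bona and Sachs \cite{BS} constructed local solutions, and global ones near stable solitary waves. Linares \cite{Lin} obtained global solutions for small data in the energy space $X^1$. Kishimoto \cite{Kis} showed that the scalar equation is locally well posed for $s\ge-1/2$ and ill posed below this value. Harrop-Griffiths \cite{HG} established the local theory of the system \eqref{eq:B} in the same range.

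The closest results to ours are those of Chen and Shan \cite[Theorem 1.1]{CS} and Harrop-Griffiths \cite[Theorem 1.2]{HG}, who independently proved global well-posedness for small data in $X$. Chen and Shan also treated small periodic data of mean zero. Both papers draw their a priori bounds from the perturbation determinant of $L_U$, averaged over two spectral branches. This use of determinants goes back to Killip, Vi\c san, and Zhang \cite{KVZ} and to Koch and Tataru \cite{KT}.

Large solutions can blow up, as Kalantarov and Ladyzhenskaya \cite{KL} and Sachs \cite{Sa} showed by variants of Levine's concavity method \cite{Lev}. For generalized Boussinesq equations, Liu \cite{Liu} gave criteria for global existence and for blow-up below the energy of the ground state. Li, Wang, and Zhang \cite{LWZ} classified even solutions slightly above that energy for high powers. In the quadratic case, Falkovich, Spector, and Turitsyn \cite{FST} and Bogdanov and Zakharov \cite{BZ} studied explicit solutions in which solitons decay or collapse. We know of no earlier necessary and sufficient condition for general data, even in the Schwartz class.

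Disconjugacy is classically tied to the factorization of an operator into real first-order factors \cite{Cop1}, and hence to Miura transformations. Charlier and Lenells \cite{CL} studied such a transformation for the good Boussinesq equation. Positivity of a Schr\"odinger operator describes the range of the Miura map, and yields global solutions, for KdV \cite{KPST} and for the Novikov--Veselov equation \cite{NPT}. Our condition is a third-order counterpart, and we show that it is also necessary.

\subsection{Main results}
Each $U_0\in X$ has a maximal solution $U\in C((T_-,T_+);X)$, which is the limit of smooth solutions on compact time intervals; see Section~\ref{subsec:local}. Its norm tends to infinity at a finite endpoint. The operator $L_U$ maps $H^{3/2}_{\rm loc}$ to $H^{-3/2}_{\rm loc}$, so the following classical notion makes sense in $X$.

\begin{definition}
For $U\in X$ and $z\in\R$, the operator $L_U-z$ is \emph{disconjugate} if no nonzero real solution $\psi\in H^{3/2}_{\rm loc}(\R)$ of $L_U\psi=z\psi$ has three distinct zeros. We put
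\[
\mathcal C=\{U\in X:\ L_U-z\text{ is disconjugate for some }z\in\R\}.
\]
\end{definition}

\begin{theorem}\label{thm:main}
For $U_0\in X$, the following statements are equivalent.
\begin{enumerate}
\item The solution is global: $T_-=-\infty$ and $T_+=\infty$.
\item The solution is global and $\sup_{t\in\R}\|U(t)\|_X<\infty$.
\item $U_0\in\mathcal C$.
\end{enumerate}
The set $\mathcal C$ is closed in $X$. For every $s\ge-1/2$, the solutions form a group on $\mathcal C\cap X^s$, and the solution map from this set to $C([-T,T];X^s)$ is continuous for every $T>0$.
\end{theorem}

\begin{remark}
The small invariant set of \cite[Theorem 1.1]{CS} and the small ball of \cite[Theorem 1.2]{HG} lie in $\mathcal C$. The flows agree there, since all are limits of smooth solutions. Theorem~\ref{thm:main} extends those flows to the largest possible domain.
\end{remark}

The equivalence of the first two statements holds in each time direction separately.

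\begin{theorem}\label{thm:bounded}
If $U_0\in X$ and $T_+=\infty$, then $\sup_{t\ge0}\|U(t)\|_X<\infty$.
\end{theorem}

For data at rest, the criterion involves only a Schr\"odinger operator.

\begin{corollary}\label{cor:rest}
Let $u_0\in H^{-1/2}(\R)$ and $v_0=0$. The solution is global if and only if
\begin{equation}\label{eq:Schr}
-\partial_x^2-\tfrac18u_0\ge-\tfrac1{16}
\end{equation}
as a quadratic form. Otherwise it blows up in finite time in both directions.
\end{corollary}

\begin{remark}
Every $u_0\le1/2$ satisfies \eqref{eq:Schr}, however large its norm or energy. The lowest eigenvalue of $-\partial_x^2-b^2\nu(\nu+1)\operatorname{sech}^2(bx)$ is $-b^2\nu^2$ for $b,\nu>0$. Hence the datum $(a\operatorname{sech}^2(bx),0)$ is global exactly when $a\le\frac12+2b$. The stationary solution $\frac32\operatorname{sech}^2(x/2)$ lies on this threshold.
\end{remark}

\begin{remark}
For general $U_0\notin\mathcal C$, we do not decide which of $T_\pm$ is finite. The bound in Theorem~\ref{thm:bounded} depends on $U_0$ itself and not just on its norm. We do not treat the circle, where disconjugacy is not necessary: the constants $u>1/2$ are stationary and violate it.
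\end{remark}

\subsection{Proof strategy}
The time part of the Lax pair, $\psi_t=\mathcal P\psi$, is a heat equation with a real potential. It transports solutions of $L_U\psi=z\psi$ and creates no sign changes. Disconjugacy therefore persists forward in time. It also persists backward, because transposition preserves disconjugacy and reverses time.

Disconjugacy implies the inequality \eqref{eq:Schr} for $u(t)$. For smooth functions, this inequality yields
\[
\int u^3\,dx\le\tfrac89\|u'\|_2^2+C\|u\|_2^2+C,
\]
and any constant below $3/2$ lets the gradient term of the energy absorb the cubic term. We carry this argument to $X$ with conserved energies $H_N$ that resemble the classical energy at frequencies below $N$. They play the role of the modified energies of \cite{CKSTT}, but are built from the determinant. This proves that (3) implies (1).

For Theorem~\ref{thm:bounded} we use concavity, as Cazenave \cite{Caz} did for finite-energy solutions of Klein--Gordon equations. The virial functional is $dH_N(U)[(0,w)]$, where $w$ is a primitive of $u$ minus a fixed low-frequency part; such a primitive also appears in \cite{LWZ}. The scale $N$ has to follow the solution. We change it only when a definite increase of the virial is available to pay for the change.

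Finally, for a bounded global solution, the Jost solutions of $L_U-z$ are positive when $z$ is large. We lower $z$. The parabolic Harnack inequality and the conserved determinant maintain positivity down to the first eigenvalue. The same holds for the transpose as $z$ increases from $-\infty$. Orthogonality of eigenfunctions forces the two ranges of $z$ to meet, and a common value gives disconjugacy.

\subsection{Notation}
The Fourier transform is unitary, $\langle\xi\rangle=(1+\xi^2)^{1/2}$, and $\jd$ is the corresponding multiplier. The projections $P_{\le N}$ and $P_{>N}$ are sharp frequency cutoffs. A datum or solution is \emph{smooth} if it takes values in every $X^s$. We write $L_U=L_0+V_U$ with $L_0=\partial_x^3-\frac14\partial_x$, and put
\[
z_k=k^3-\tfrac14k,\qquad \omega=\tfrac1{2\sqrt3},\qquad z_*=\tfrac1{12\sqrt3},\qquad \bar U=(u,-v).
\]
The formal transpose of $L_U$ is $L_U^{\mathsf T}=-L_{\bar U}$. If $U(t)$ is a solution, so is $\bar U(-t)$. For $N\ge1$, set
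\begin{align*}
\alpha_N(U)^2&=N^{-2}\int\Bigl[\frac{|\widehat u|^2}{N+|\xi|}+\frac{|\widehat v|^2}{(N+|\xi|)^3}\Bigr]d\xi,\\
K_N(U)&=\int\frac{N^3}{(N+|\xi|)^3}\bigl[\langle\xi\rangle^2|\widehat u|^2+|\widehat v|^2\bigr]d\xi.
\end{align*}
Each $\alpha_N$ is an equivalent norm on $X$, and
\begin{equation}\label{eq:norms}
\alpha_N(U)\le N^{-1}\|U\|_X,\qquad \alpha_k\le\frac Nk\alpha_N\quad(k\ge N),\qquad \alpha_N^2\le2N^{-3}K_N.
\end{equation}
For $U\ne0$, the quantity $K_N$ increases with $N$, while $N^{-3}K_N$ decreases strictly to zero. This convergence is uniform on compact subsets of $X$.

Section~\ref{sec:prelim} collects the local theory and the basic properties of $L_U$. Section~\ref{sec:heat} proves that $\mathcal C$ is invariant, and Section~\ref{sec:energy} that its elements are global. Theorem~\ref{thm:bounded} is proved in Section~\ref{sec:virial}. Section~\ref{sec:Jost} proves necessity and completes the argument.

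\section{Preliminaries}\label{sec:prelim}
We state the results taken from \cite{CS,HG} and extend conservation of the determinant to large solutions. We then reduce the spectral equation to a system with locally integrable coefficients.

\subsection{Local solutions}\label{subsec:local}
After a fixed rescaling of $x$ and $t$, \cite[Theorem 1.3]{HG} reads as follows.

\begin{proposition}\label{prop:local}
For every $R>0$ there is $T>0$ such that, for every $s\ge-1/2$, the system \eqref{eq:B} is locally well posed in $X^s$ on $[-T,T]$ for data with $\|U_0\|_X<R$. Thus smooth data have unique smooth solutions on $[-T,T]$, and the solution map extends continuously from $\{U_0\in X^s:\|U_0\|_X<R\}$ to $C([-T,T];X^s)$.
\end{proposition}

Iteration gives the maximal solution, the blow-up alternative in $X$, and persistence of $X^s$ regularity. It also gives continuous dependence on compact subintervals of $(T_-,T_+)$.

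\subsection{The perturbation determinant}
For $k\ge1$, let $m_k(\eta)=(-i(\eta^3+\eta/4)-z_k)^{-1}$ be the symbol of $(L_0-z_k)^{-1}$, and put
\[
\begin{gathered}
B_k(U)=(L_0-z_k)^{-1/2}V_U(L_0-z_k)^{-1/2},\\
A_k(U)=\sum_{n\ge2}\frac{(-1)^{n+1}}n\operatorname{Tr}B_k(U)^n,\qquad
s_k(U)=-\tfrac12\bigl[A_k(U)+A_k(\bar U)\bigr].
\end{gathered}
\]
By transposition, $s_k$ is the two-branch average of \cite{CS}. The next facts are contained in \cite[Lemmas 3.1--3.3 and 3.5]{CS} and the proof of the first of those lemmas.

\begin{lemma}\label{lem:CS}
There is an absolute constant $\eps_*>0$ such that the following hold for $k\ge1$.
\begin{enumerate}
\item One has $|m_k(\eta)|\sim(k+|\eta|)^{-3}$, and the kernel
\[
\frac{|\eta+\eta'|\,|\widehat u(\eta-\eta')|+|\widehat v(\eta-\eta')|}{(k+|\eta|)^{3/2}(k+|\eta'|)^{3/2}}
\]
has $L^2(\R^2)$ norm $\lesssim\alpha_k(U)$. In particular, $\|B_k(U)\|_{\rm HS}\lesssim\alpha_k(U)$.
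\item For $\alpha_k(U)\le\eps_*$, the series $A_k(U)$ is the real logarithm of $\det_2(I+B_k(U))$. With $d_k=3k^2-\frac14$, the quadratic part of $s_k$ is
\[
\int b_k(\xi)\bigl[\langle\xi\rangle^2|\widehat u|^2+|\widehat v|^2\bigr]d\xi,\qquad
b_k(\xi)=\frac{k}{16d_k\bigl(\xi^4+(3k^2+\frac12)\xi^2+d_k^2\bigr)}.
\]
\item $A_k$ is constant along a smooth solution on any interval where $\alpha_k\le\eps_*$.
\end{enumerate}
\end{lemma}

We shall need the Fourier form of the traces. Let $\Gamma_n=\{\xi\in\R^n:\sum\xi_j=0\}$, with its measure normalized by $\int_{\Gamma_n}\prod\widehat f_j(\xi_j)=\int\prod f_j\,dx$. Then $\operatorname{Tr}B_k^n$ is the sum, over all choices $f_j\in\{u,v\}$, of
\begin{equation}\label{eq:loop}
\int_{\Gamma_n}\Bigl(\frac1{2\pi}\int_\R\prod_{j=1}^nm_k(\eta_j)\nu_j\,d\eta_1\Bigr)\prod_{j=1}^n\widehat f_j(\xi_j),\qquad \eta_{j+1}=\eta_j-\xi_j.
\end{equation}
Here $\nu_j=i(\eta_j+\eta_{j+1})/4$ in a $u$-slot and $\nu_j=1/(4\sqrt3)$ in a $v$-slot.

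An exponential weight continues the determinant to a half-plane and removes the size restriction from its conservation. Put $L_U^\omega=e^{-\omega x}L_Ue^{\omega x}$.

\begin{lemma}\label{lem:det}
There is a function $\Delta(z;U)$, analytic in $\Re z>-z_*$ and continuous in $U\in X$, with the following properties.
\begin{enumerate}
\item $\Delta(z;U)=0$ exactly when $L_U^\omega-z:H^{3/2}\to H^{-3/2}$ has a kernel. Otherwise the inverse has norm at most $C/|\Delta(z;U)|$, uniformly for $U$ in bounded sets and $z$ in compact sets.
\item $\Delta(z_k;U)=\det_2(I+B_k(U))$ for $k\ge1$.
\item $\Delta(z;\cdot)$ is conserved by every solution. In particular, $s_k(U(t))$ has the same value at all times at which $\alpha_k(U(t))\le\eps_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define $\Delta$ as a regularized determinant and compare traces. One has $L_U^\omega=L_0^\omega+V_{(u,u+v)}$, and $L_0^\omega$ has symbol $-z_*-3\omega\eta^2-i\eta^3$. By Lemma~\ref{lem:CS}(1) with $k=1$, the operator $S=(L_0^\omega-z)^{-1}V_{(u,u+v)}$ is Hilbert--Schmidt on $H^{3/2}$. Set $\Delta=\det_2(I+S)$. Part (1) follows from Carleman's inequality \cite[Section XI.6]{DS},
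\[
\|\det{}_2(I+S)\,(I+S)^{-1}\|\le\exp\bigl(\tfrac12+\tfrac12\|S\|_{\rm HS}^2\bigr).
\]

For Schwartz $U$ and $z=z_k$, the trace of $S^n$ is given by \eqref{eq:loop} with $\eta_j$ replaced by $\eta_j-i\omega$. The roots of $\kappa^3-\kappa/4=z_k$ have real parts $k$ and $-k/2$, so the contour can be moved back. The two determinants in (2) thus agree for small multiples of $U$. Analyticity in the multiple and density prove (2).

For a smooth solution on a compact interval, Lemma~\ref{lem:CS}(3) applies to all large $k$. Analyticity in $z$ gives conservation of $\Delta$, and smooth approximation gives (3).
\end{proof}

\subsection{A first-order system}
We use the products $H^{1/2}\cdot H^{-1/2}\subset H^{-3/2}$ and $H^{3/2}\cdot H^s\subset H^s$ for $s=\pm\frac12,\pm\frac32$ \cite[Lemma 2.1]{CS}, and the embedding $H^{1/2}\subset L^p$ for $2\le p<\infty$. Let $\mathcal E_z(U)$ be the space of real solutions $\psi\in H^{3/2}_{\rm loc}$ of $L_U\psi=z\psi$.

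\begin{lemma}\label{lem:system}
Let $R>0$ and let $k$ be sufficiently large in terms of $R$. For $\|U\|_X\le R$ there are real functions $h,r,\mathfrak e$ such that
\[
U\longmapsto\bigl(h-k,\ r,\ \mathfrak e-k^2+\tfrac14\bigr)\in H^{1/2}\times H^{1/2}\times L^2
\]
is bounded, continuous, and zero at $U=0$, and such that the following hold with
\[
\mathbf M=\begin{pmatrix}h&1&0\\0&-r&1\\z-z_k&-\mathfrak e&r-h\end{pmatrix}.
\]
\begin{enumerate}
\item The map $Y\mapsto Y_1$ is a bijection from the solutions of $Y'=\mathbf MY$ onto $\mathcal E_z(U)$. The map $Z\mapsto Z_3$ is a bijection from the solutions of $Z'=-\mathbf M^{\mathsf T}Z$ onto $\mathcal E_{-z}(\bar U)$.
\item With constants depending only on $R$, $k$, and a bound for $|z|$,
\begin{equation}\label{eq:equiv}
\begin{gathered}
|Y(x)|\lesssim e^{\beta|x-x'|}|Y(x')|,\\
|Y(x)|\sim\|Y_1\|_{L^2(x-1,x+1)}\sim\|Y_1\|_{H^{3/2}(x-1,x+1)}.
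\end{gathered}
\end{equation}
The same bounds hold for $Z$ and $Z_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We solve a Riccati equation and use it to split off a first-order factor. The equation is
\[
h''+3hh'+h^3+\mathfrak ah+\tfrac12\mathfrak a'+\mathfrak b=z_k.
\]
With $h=k+k\tilde h(kx)$, $u=k^2\tilde u(kx)$, and $v=k^3\tilde v(kx)$, it becomes
\[
\tilde h''+3\tilde h'+\bigl(3-\tfrac1{4k^2}\bigr)\tilde h
=-\tfrac32(\tilde h^2)'-3\tilde h^2-\tilde h^3-\tfrac12\tilde u(1+\tilde h)-\tfrac14\tilde u'-\tfrac1{4\sqrt3}\tilde v.
\]
The left side is an isomorphism $H^{1/2}\to H^{-3/2}$, uniformly in $k$, and $\|(\tilde u,\tilde v)\|_X\sim\alpha_k(U)\le R/k$. The contraction principle gives $h$. Put
\[
r=2(h-k)+\tfrac12\partial_x^{-1}P_{>1}u,\qquad
\mathfrak e=h^2-\tfrac14+\tfrac12P_{\le1}u-r(h-r).
\]
Expansion for smooth functions, followed by continuity of the products, gives
\[
L_U-z_k=\bigl[(\partial_x+h-r)(\partial_x+r)+\mathfrak e\bigr](\partial_x-h)\quad\text{on }H^{3/2}_{\rm loc}.
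\]
In particular, $\exp\int_0^xh\in\mathcal E_{z_k}(U)$, so $h$ is smooth when $U$ is.

For $\psi\in\mathcal E_z(U)$, set $Y_1=\psi$, $Y_2=\psi'-h\psi$, and $Y_3=Y_2'+rY_2$. The derivative of $Y_3\exp\int_0^x(h-r)$ is locally integrable. Hence $Y$ is absolutely continuous and $Y'=\mathbf MY$. Conversely, a solution $Y$ lies in $H^1_{\rm loc}$, and the first row gives $Y_1\in H^{3/2}_{\rm loc}$. For smooth $U$, transposing the factorization shows that $Z_3\in\mathcal E_{-z}(\bar U)$. Continuous dependence of the systems for $U$ and $\bar U$ extends this to all $U$. The map $Z\mapsto Z_3$ is injective and both spaces have dimension three, so (1) follows.

Gronwall's inequality and the first row give all bounds in \eqref{eq:equiv} except $|Y(x)|\lesssim\|Y_1\|_{L^2(x-1,x+1)}$. If this failed, translation would produce solutions with $|Y(0)|=1$ and $Y_1\to0$ in $L^2(-1,1)$. Along a subsequence, the solutions converge uniformly on $[-1,1]$ and the coefficients converge weakly in $L^2(-1,1)$. The limit solves a system of the same form with $Y_1=0$. Its first two rows force $Y=0$, a contradiction. The proof for $Z$ is the same.
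\end{proof}

If $Y$ corresponds to the parameter $z$ and $Z$ to $z'$, then
\begin{equation}\label{eq:Green}
(Z\cdot Y)'=(z-z')Z_3Y_1.
\end{equation}
Since $\operatorname{tr}\mathbf M=0$, the cross product of two solutions of either system solves the other one.

\section{Disconjugacy and the heat flow}\label{sec:heat}
We give several forms of disconjugacy, all classical for regular coefficients \cite{Cop1}. One of them is preserved by the heat equation, and another by transposition.

\subsection{Equivalent conditions}
Let $\Phi(x,s)$ be the transfer matrix of $Y'=\mathbf MY$, and let $\mathfrak c(x,s)=\Phi(x,s)_{13}$ be the Cauchy function. A function has \emph{three sign changes} if it takes nonzero values of alternating sign at four successive points.

\begin{lemma}\label{lem:disc}
For $U\in X$ and $z\in\R$, the following are equivalent.
\begin{enumerate}
\item[(a)] $L_U-z$ is disconjugate.
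\item[(b)] No element of $\mathcal E_z(U)$ has three sign changes.
\item[(c)] $\mathfrak c(x,s)>0$ whenever $x\ne s$.
\item[(d)] For every $s$ there are solutions $Y,Z$ of the two systems with $Z\cdot Y=0$ and with $Y_1,Z_3>0$ on $(s,\infty)$.
\item[(e)] $L_{\bar U}+z$ is disconjugate.
\end{enumerate}
These conditions define a closed subset of $X\times\R$, and they imply
\begin{equation}\label{eq:form}
-\partial_x^2-\tfrac18u\ge-\tfrac1{16}.
\end{equation}
\end{lemma}

\begin{proof}
We prove the cycle (a)--(d), then duality, and finally \eqref{eq:form}. Clearly (a) implies (b).

Assume (b). The system gives $\mathfrak c(x,s)=\frac12(x-s)^2(1+o(1))$ as $x\to s$. If $\mathfrak c(\cdot,s)$ were negative somewhere, subtracting a small solution that is positive at $s$ would create three sign changes. Thus $\mathfrak c\ge0$. Suppose that $\mathfrak c(x_1,s)=0$ with $x_1\ne s$. Since $(Y_1e^{-\int h})'=Y_2e^{-\int h}$, the second component also vanishes at $x_1$. Hence $\mathfrak c(\cdot,s)$ is a positive multiple of $\mathfrak c(\cdot,x_1)$. For $s'\ne s$ near $s$ and $x_1'\ne x_1$ near $x_1$, the solution $\mathfrak c(\cdot,s')+\mathfrak c(\cdot,x_1')$ is positive at both $s$ and $x_1$. Subtracting a small multiple of it from $\mathfrak c(\cdot,s)$ contradicts (b). This proves (c).

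Given (c), take $Y(x)=\Phi(x,s)\mathbf e_3$ and $Z(x)=\Phi(s,x)^{\mathsf T}\mathbf e_1$. Then $Y_1=\mathfrak c(x,s)$, $Z_3=\mathfrak c(s,x)$, and $Z\cdot Y=0$, which is (d).

Assume (d). For any solution $\widetilde Y$, put $\Xi=Y\times\widetilde Y$. Since $Z\times\Xi=(Z\cdot\widetilde Y)Y$, on $(s,\infty)$ we have
\[
\Bigl(\frac{\widetilde Y_1}{Y_1}\Bigr)'=\frac{\Xi_3}{Y_1^2},\qquad
\Bigl(\frac{\Xi_3}{Z_3}\Bigr)'=(Z\cdot\widetilde Y)\frac{Y_1}{Z_3^2}.
\]
If $\widetilde Y_1$ has three zeros, choose $s$ to their left. Rolle's theorem shows that the constant $Z\cdot\widetilde Y$ vanishes, then that $\Xi_3=0$, and then that $\widetilde Y_1=0$. This is (a). The same formulas hold with $Y,Z$ and the indices $1,3$ interchanged, so (d) also implies (e). Applying this to $(\bar U,-z)$ shows that (e) implies (a). Condition (b) is closed by continuous dependence.

For \eqref{eq:form}, let $\varphi\in C_c^\infty$ be real, and take $s$ to the left of an interval $I$ containing its support. For smooth data close to $U$, the functions $\psi=\mathfrak c(\cdot,s)$ and $\phi=\mathfrak c(s,\cdot)$ are positive on $I$. The expression $\phi\psi''-\phi'\psi'+\phi''\psi+\mathfrak a\phi\psi$ is constant, and it vanishes at $s$. With $d=(\log\psi\phi)'$, this says
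\[
\mathfrak a=-d'-\tfrac14d^2-\tfrac34\bigl((\log(\psi/\phi))'\bigr)^2\quad\text{on }I.
\]
Therefore $\int\mathfrak a\varphi^2\le\int(2d\varphi\varphi'-\frac14d^2\varphi^2)\le4\int\varphi'^2$. The limit of this inequality is \eqref{eq:form}.
\end{proof}

\subsection{Transport of solutions}
Let $U$ be a solution with $\|U(t)\|_X\le R$ on the interval under consideration, and let $\varpi$ be a Lipschitz function of $x$. The bound $|\langle u,\varphi^2\rangle|\lesssim R\|\varphi\|_2\|\varphi\|_{H^1}$ and the energy method solve $\psi_t=\mathcal P\psi$ forward in time in $L^2(e^{-2\varpi}dx)$. The propagator $\mathcal U(t,s)$ depends continuously on $u\in C_tH^{-1/2}$. Its norm is at most $e^{C(t-s)}$, where $C$ depends on $R$ and $\|\varpi'\|_\infty$.

The propagator preserves nonnegativity and does not increase the number of sign changes. For smooth $u$, this is Sturm's principle. It follows from the Trotter formula, because Gaussian convolution \cite{Kar} and multiplication by a positive function have both properties. Both properties pass to limits in $L^2_{\rm loc}$, which covers general $u$.

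\begin{lemma}\label{lem:transport}
For $s\le t$, the map $\mathcal U(t,s)$ is a bijection from $\mathcal E_z(U(s))$ onto $\mathcal E_z(U(t))$. If $L_{U(t)}-z$ is disconjugate at one time, then it is disconjugate on all of $(T_-,T_+)$.
\end{lemma}

\begin{proof}
We treat smooth solutions first. Take $\varpi=2\beta|x|$, with $\beta>0$ as in \eqref{eq:equiv}. For $\psi(s)\in\mathcal E_z(U(s))$, all derivatives of $\psi(t)=\mathcal U(t,s)\psi(s)$ lie in the weighted space. By the Lax equation, $(L_U-z)\psi$ solves the heat equation with zero data, and so it vanishes. Eliminating higher derivatives gives a linear system in $t$ for $(\psi,\psi',\psi'')$. Its diagonal is $\sqrt3\,\mathfrak a\,(\frac23,-\frac13,-\frac13)$, which has sum zero. Thus the Wronskian of three solutions is constant in time. This Wronskian is the determinant of their vectors $Y$.

For a general solution, take smooth approximations and the three solutions with $Y=\mathbf e_1,\mathbf e_2,\mathbf e_3$ at $x=0$ and time $s$. They converge in the weighted space at time $s$, and hence at time $t$. By \eqref{eq:equiv}, their vectors $Y$ at time $t$ converge along a subsequence to solutions of the limiting system. The determinant remains one. This proves the bijection.

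Condition (b) of Lemma~\ref{lem:disc} now propagates forward. Applying this to $\bar U(-t)$ and $-z$, and using condition (e), propagates disconjugacy backward.
\end{proof}

\section{Modified energies and global existence}\label{sec:energy}
We construct a conserved energy at each frequency scale and estimate its nonlinear terms relative to $K_N$. We then show that growth through one scale takes a definite time when \eqref{eq:form} holds.

\subsection{Expansion of the energies}
For large $N$ and $\alpha_N(U)\le\eps_*$, define
\begin{equation}\label{eq:HN}
H_N(U)=\int_N^\infty\rho_N(k)s_k(U)\,dk,\qquad
\rho_N(k)=\gamma_NN^3k\bigl(32\cdot\mathbf 1_{k>2N}-1\bigr).
\end{equation}
The factor $32$ makes $\int_N^\infty\rho_Nk^{-7}dk=0$. Put $\mu_N(\xi)=2\int_N^\infty\rho_Nb_k(\xi)\,dk$, and choose $\gamma_N$ so that $\mu_N(0)=1$. Since $b_k(0)=(432k^5)^{-1}+O(k^{-7})$, we have $\gamma_N=216+O(N^{-2})$. Also,
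\[
\mu_N=2\gamma_NN^3\int_N^\infty k(128b_{2k}-b_k)\,dk,\qquad
128b_{2k}\ge256(d_k/d_{2k})^3b_k\ge2b_k.
\]
The bounds $b_k(\xi)\sim k^{-1}(k+|\xi|)^{-4}$ and $|b_k(\xi)-b_k(0)|\lesssim\xi^2k^{-7}$ therefore give
\begin{equation}\label{eq:mu}
\mu_N\sim\frac{N^3}{(N+|\xi|)^3},\qquad |\mu_N-1|\lesssim\frac{\xi^2}{N^2},\qquad
|\mu_{2N}-\mu_N|\lesssim\frac{\xi^2}{N^2}\mu_N.
\end{equation}
Write $\langle f,g\rangle_N=\int\mu_N\widehat f\,\overline{\widehat g}\,d\xi$, with norm $\|\cdot\|_N$. The quadratic part of $H_N$ is
\[
Q_N(U)=\tfrac12\|\jd u\|_N^2+\tfrac12\|v\|_N^2\sim K_N(U).
\]
Fix an even $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$ and nonnegative inverse Fourier transform. Take its support so small that $\chi(\xi/N)^2\le\frac98\mu_N(\xi)$. The multiplier $\chi_N$ with symbol $\chi(\xi/N)$ is convolution with a probability density.

The direct trace bound for $H_N-Q_N$ can be much larger than $K_N$. The next lemma shows that only the classical cubic term has this defect.

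\begin{lemma}\label{lem:energy}
Decrease $\eps_*$ if necessary. For large $N$, the functional $H_N$ is analytic where $\alpha=\alpha_N(U)<\eps_*$, and the following hold there with absolute constants:
\begin{gather}
|H_N-Q_N|\lesssim N^5\alpha^3,\qquad
H_N=Q_N-\tfrac13\int(\chi_Nu)^3dx+O(\alpha K_N),\label{eq:H1}\\
\begin{split}
dH_N[(f-u,v)]={}&\tfrac12\|\jd u\|_N^2+\tfrac52\|v\|_N^2-3H_N\\
&+\langle\jd u,\jd f\rangle_N+O\bigl((\alpha+\|\widehat f\|_1)K_N\bigr),
\end{split}\label{eq:H2}\\
\bigl|dH_N[(0,w)]-\langle v,w\rangle_N\bigr|\lesssim\alpha\|v\|_N\|w\|_N.\label{eq:H3}
\end{gather}
Here $f,w\in L^2$ are real. If also $K_N(U)\le N^3$, then
\begin{equation}\label{eq:H4}
\bigl|dH_N[(0,w)]-\langle v,w\rangle_N\bigr|\lesssim\|\langle\xi\rangle\widehat w\|_1.
\end{equation}
\end{lemma}

\begin{proof}
We split each multilinear symbol into its value at zero frequency and a remainder, compute the first few values, and sum the series.

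Let $H^{p,q}$ be the part of $H_N$ of degree $p$ in $u$ and $q$ in $v$. Only even $q$ occur. Throughout, $n=p+q\ge3$ and $k\ge N$, and powers of $n$ are absorbed into $C^n$. Let $M_k(\xi)$ be the symbol on $\Gamma_n$ of the corresponding part of $A_k$. It is $\frac{(-1)^{n+1}}n\binom np$ times the average of the inner integral in \eqref{eq:loop} over all orderings of the slots.

\smallskip\noindent\emph{A majorant.} In that average, replace $m_k(\eta)$ by $(k+|\eta|)^{-3}$ and $\nu_j$ by $|\nu_j|$. Add $k^{1-2p-3q}\mathbf 1_{|\xi|_\infty\le k}$, and call the result $\mathfrak M_k$. Then $|M_k|\le C^n\mathfrak M_k$ and
\begin{equation}\label{eq:major}
\int_{\Gamma_n}\mathfrak M_k\prod|\widehat f_j(\xi_j)|\le C^n\prod\alpha_k(f_j),
\end{equation}
where $\alpha_k(f)$ means $\alpha_k(f,0)$ in a $u$-slot and $\alpha_k(0,f)$ in a $v$-slot. Any one factor may be replaced by $k^{-d}\|\widehat f\|_1$, where $d=2$ in a $u$-slot and $d=3$ in a $v$-slot. Indeed, the first part of $\mathfrak M_k$ gives traces of products of operators. Their Hilbert--Schmidt norms are bounded by Lemma~\ref{lem:CS}(1), and their operator norms are $\lesssim k^{-d}\|\widehat f\|_1$. For the added part, use Young's inequality with
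\[
\|\mathbf 1_{|\xi|\le k}\widehat f\|_2\lesssim k^{d-1/2}\alpha_k(f),\qquad
\|\mathbf 1_{|\xi|\le k}\widehat f\|_1\lesssim k^d\alpha_k(f).
\]
Since $|\rho_N|\lesssim N^3k$, \eqref{eq:norms} and \eqref{eq:major} give $|H^{p,q}|\le C^nN^5\alpha^n$. This proves analyticity and the first bound in \eqref{eq:H1}.

\smallskip\noindent\emph{Separation of the local part.} We claim that
\begin{equation}\label{eq:Taylor}
\Bigl|M_k(\xi)-M_k(0)\prod\chi(\xi_j/N)\Bigr|\le C^n\mathfrak M_k(\xi)\min\{1,|\xi|_\infty/N\}^{\iota},
\end{equation}
with $\iota=1$ in general and $\iota=2$ when $q=0$. For $|\xi|_\infty\le N/(2n)$, all $\eta_j$ lie within $k/2$ of $\eta_1$. Hence the derivatives of $M_k$ of order $l\le2$ are bounded by $C^nk^{1-2p-3q-l}$, and Taylor's formula applies. When $q=0$, the symbol is symmetric on $\Gamma_n$, so its gradient vanishes at the origin. For $|\xi|_\infty>N/(2n)$, the two terms can be bounded separately. This proves \eqref{eq:Taylor}. Accordingly,
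\[
H^{p,q}=c_{p,q}\int(\chi_Nu)^p(\chi_Nv)^qdx+\mathcal R^{p,q},\qquad
c_{p,q}=-\int_N^\infty\rho_NM_k(0)\,dk.
\]

\smallskip\noindent\emph{The local coefficients.} For constants $u,v$, the number $M_k(0)$ is the coefficient of $u^pv^q$ in
\[
\frac1{2\pi}\int\log\bigl[1+m_k(\eta)(\tfrac i2\eta u+\mathfrak b)\bigr]d\eta=\kappa-k,
\]
where $\kappa$ is the root of $\kappa^3+\mathfrak a\kappa+\mathfrak b=z_k$ near $k$. To verify this identity, differentiate in $\mathfrak a$ and $\mathfrak b$ and take the residue at $i\eta=\kappa$. Lagrange inversion gives
\[
\kappa=\sum_{j\ge0}\ell_j\mathfrak a^j(z_k-\mathfrak b)^{(1-2j)/3},\qquad
\ell_j=\frac{(-1)^j}{j+1}\binom{(j+1)/3}{j}.
\]
In particular, $\ell_2=\ell_5=0$ and $\ell_3=1/81$. Thus $M_k(0)$ is a fixed multiple of $\ell_pk^{1-2p-3q}$, up to an error $O_{p,q}(k^{-1-2p-3q})$. For $(p,q)=(3,0)$, the leading term is $1/(648k^5)$. For $(4,0)$ and $(1,2)$, it is a multiple of $k^{-7}$, which $\rho_N$ annihilates. Consequently,
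\begin{equation}\label{eq:cpq}
\begin{gathered}
|c_{p,q}|\le C^nN^{6-2p-3q},\qquad c_{3,0}=-\tfrac13+O(N^{-2}),\\
|c_{4,0}|+|c_{1,2}|\lesssim N^{-4},\qquad |c_{5,0}|+|c_{2,2}|\lesssim N^{-6}.
\end{gathered}
\end{equation}

\smallskip\noindent\emph{Proof of \eqref{eq:H1}--\eqref{eq:H3}.} Let $\theta$ be the multiplier $\langle\xi\rangle/(N+|\xi|)$. Then
\begin{equation}\label{eq:good}
\alpha_k(\theta u,v)\le k^{-1}N^{-3/2}K_N^{1/2}.
\end{equation}
On $\Gamma_n$, the largest frequency is at most $n$ times the second largest. The squared minimum in \eqref{eq:Taylor} is therefore at most $Cn\sum_{j\ne l}\theta(\xi_j)\theta(\xi_l)$. Thus $\mathcal R^{n,0}$ has two factors obeying \eqref{eq:good}, and so does $H^{p,q}$ when $q\ge2$. By \eqref{eq:major}, each of these terms is at most
\begin{equation}\label{eq:two}
C^n\int_N^\infty N^3k\cdot k^{-2}N^{-3}K_N\,(N\alpha/k)^{n-2}dk\le C^n\alpha^{n-2}K_N.
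\end{equation}
For $g=\chi_Nu$, we have $\|g\|_\infty\lesssim N^2\alpha$ and $\|g\|_{H^1}^2\lesssim K_N$, as well as
\[
\int g^6dx\lesssim\|g\|_2^4\|g'\|_2^2\lesssim N^6\alpha^4K_N.
\]
Use the first two bounds for $n\le5$, and the first and third for $n\ge6$. With \eqref{eq:cpq}, they bound $(c_{3,0}+\frac13)\int g^3$ and each $c_{n,0}\int g^n$, $n\ge4$, by $C^n\alpha^{n-2}K_N$. Summation proves \eqref{eq:H1}.

By homogeneity,
\[
dH_N[(-u,v)]+3H_N=\sum_{p+q\ge2}(3+q-p)H^{p,q}.
\]
The term $H^{3,0}$ drops out, and the other nonquadratic terms sum to $O(\alpha K_N)$. Placing $f$ in the distinguished factor of \eqref{eq:major} gives
\[
|dH^{p,q}[(f,0)]|\le C^nN^3\alpha^{n-1}\|\widehat f\|_1\lesssim C^n\alpha^{n-3}K_N\|\widehat f\|_1.
\]
This proves \eqref{eq:H2}. Since $q$ is even, each term of $dH^{p,q}[(0,w)]$ contains a factor $v$ besides $w$. The calculation \eqref{eq:two} with these two factors proves \eqref{eq:H3}.

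\smallskip\noindent\emph{Proof of \eqref{eq:H4}.} Now \eqref{eq:good} is at most $k^{-1}$. We place $w$ in the distinguished factor of \eqref{eq:major}. When $q\ge4$, two factors $v$ give the bound
\[
C^n\alpha^{n-3}\|\langle\xi\rangle\widehat w\|_1\int_N^\infty N^3k\cdot k^{-3}k^{-2}dk\le C^n\alpha^{n-3}\|\langle\xi\rangle\widehat w\|_1.
\]
For $\mathcal R^{p,2}$, the minimum in \eqref{eq:Taylor} is at most $Cn\sum\theta(\xi_j)$, where the sum omits the slot occupied by $v$. If $\theta$ falls on a factor $u$, the same bound follows from \eqref{eq:good}. If it falls on $w$, use $\|\theta\widehat w\|_1\le N^{-1}\|\langle\xi\rangle\widehat w\|_1$, and use $\alpha_k(u)\le N/k$ for one factor $u$. This again gives the same bound. Finally, $\|\chi_Nu\|_{H^1}+\|\chi_Nv\|_2\lesssim N^{3/2}$, so the local terms contribute at most
\[
\sum_{p\ge1}|c_{p,2}|(CN^{3/2})^{p+1}\|\widehat w\|_1
\lesssim\Bigl(N^{-1}+\sum_{p\ge3}C^pN^{(3-p)/2}\Bigr)\|\widehat w\|_1\lesssim\|\widehat w\|_1.\qedhere
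\]
\end{proof}

\subsection{Growth through one scale}
Let $U$ be a maximal solution, and let $\eps<\eps_*$ be a small absolute constant. We write $\alpha_N(t)$ and $K_N(t)$ for the values at $U(t)$. From now on $N$ is dyadic. Lemma~\ref{lem:det}(3), \eqref{eq:norms}, and \eqref{eq:H1} show that, as $N\to\infty$,
\begin{equation}\label{eq:cons}
H_N(U(t))=H_N(U_0)=o(N^3)\qquad\text{whenever }\alpha_N(t)\le\eps.
\end{equation}
No bound is needed at the intermediate times.

An \emph{$N$-ramp} is an interval $(s,s')$ on which $\eps/2<\alpha_N<\eps$, with $\alpha_N(s)=\eps/2$ and $\alpha_N(s')=\eps$. Since $\alpha_{2N}\le\alpha_N/2$, distinct ramps are disjoint, even if their scales differ.

\begin{lemma}\label{lem:ramp}
If $N$ is sufficiently large in terms of $U_0$ and $\eps$, then every $N$-ramp $I$ satisfies
\[
\int_IK_N\,dt\gtrsim\eps^2N^3,\qquad\int_I\|v\|_N\,dt\gtrsim\eps N^{1/2}.
\]
\end{lemma}

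\begin{proof}
We show that the growth occurs in the low frequencies of $u$. Let
\[
y(t)^2=N^{-2}\int_{|\xi|\le N}(N+|\xi|)^{-1}|\widehat u|^2d\xi,\qquad y\ge0.
\]
On $I$, \eqref{eq:H1} and \eqref{eq:cons} give $0\le\alpha_N^2-y^2\le4N^{-5}K_N\lesssim\eps^3$. Hence $y$ grows from at most $\eps/2$ to at least $3\eps/4$. The equation $u_t=v_x$ gives $|(y^2)'|\lesssim N^{-3}K_N$ and $|y'|\lesssim N^{-1/2}\|v\|_N$. Integration over $I$ proves both bounds.
\end{proof}

\subsection{Global existence for disconjugate data}
The form bound \eqref{eq:form} controls the cubic term without any restriction on size.

\begin{lemma}\label{lem:cubic}
If $g\in H^\infty(\R)$ is real and $-\partial_x^2-\frac18g\ge-\frac1{16}$, then
\[
\int g^3dx\le\tfrac89\|g'\|_2^2+C\|g\|_2^2+C,
\]
where $C$ is absolute.
\end{lemma}

\begin{proof}
We pass to a Riccati variable and complete a square. Put $W=g/8$. The hypothesis provides a positive solution of $\varphi''=(\frac1{16}-W)\varphi$ on $\R$. Let $y=-\varphi'/\varphi$ and $\Theta=y^2-\frac1{16}$, so that $y'=W+\Theta$. Since $W\to0$ at infinity, we have $|y|\le1$ for large $|x|$; otherwise $y$ would blow up within a bounded distance. Integrating
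\[
W^2=y'^2+\Theta^2-2\bigl(\tfrac13y^3-\tfrac1{16}y\bigr)'
\]
gives $\|\Theta\|_2^2\le\|W\|_2^2+C$. With $S=9W^2y+24W\Theta y+144\int_0^y(\eta^2-\frac1{16})^2d\eta$, differentiation gives
\[
W'^2+S'=\bigl(W'+y(9W+12\Theta)\bigr)^2+9W^3+3W(W+\Theta)-\tfrac1{16}(9W+12\Theta)^2.
\]
The function $S$ is bounded near infinity by an absolute constant. Thus $9\int W^3\le\|W'\|_2^2+C\|W\|_2^2+C$, which is the assertion.
\end{proof}

\begin{proposition}\label{prop:suff}
If $U_0\in\mathcal C$, then the solution is global and remains in $\mathcal C$.
\end{proposition}

\begin{proof}
We bound the length of the ramps from below. By Lemmas~\ref{lem:transport} and~\ref{lem:disc}, the solution stays in $\mathcal C$ and $u(t)$ satisfies \eqref{eq:form}. So does $g=\chi_Nu(t)$, which is an average of translates of $u(t)$. Our choice of $\chi$ gives $\frac89\|g'\|_2^2\le\|\jd u\|_N^2$. On an $N$-ramp, \eqref{eq:H1} and Lemma~\ref{lem:cubic} yield
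\[
H_N\ge\tfrac16\|\jd u\|_N^2+\tfrac12\|v\|_N^2-C\eps K_N-C\|g\|_2^2-C.
\]
Since $\|g\|_2^2\lesssim\eps^2N^3$, \eqref{eq:cons} gives $K_N\lesssim\eps^2N^3$ there when $N$ is large. By Lemma~\ref{lem:ramp}, the ramp has length $\gtrsim1$.

If $T_+<\infty$, then $\|U(t)\|_X\to\infty$, and $(0,T_+)$ contains an $N$-ramp for every large $N$. These ramps are disjoint, which is impossible. Since $\bar U_0\in\mathcal C$, time reversal gives $T_-=-\infty$.
\end{proof}

\section{The virial argument and uniform bounds}\label{sec:virial}
This section proves Theorem~\ref{thm:bounded} and makes no use of disconjugacy. We first record the virial identity and the differential inequality to which it leads.

\subsection{The virial identity and a concavity lemma}
\begin{lemma}\label{lem:virial}
Let $U$ be a solution with $\alpha_N(t)<\eps_*$ on an interval, and let $w\in C_tH^{1/2}$ satisfy $w_t=v$. Then
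\[
\frac d{dt}\,dH_N(U)[(0,w)]=dH_N(U)[(-w_x,v)].
\]
\end{lemma}

\begin{proof}
Let $F$ be the vector field of \eqref{eq:B}. Conservation gives $dH_N(U)[F(U)]=0$ for every smooth $U$ in the domain. The derivative of $F$ in the direction $(0,w)$ is $(w_x,0)$, so
\[
d^2H_N[F,(0,w)]=-dH_N[(w_x,0)].
\]
This proves the smooth case. In general, approximate $U$ by smooth solutions $U_n$, approximate $w$ at one time, and solve $\partial_tw_n=v_n$. Since $\partial_xw_n-u_n$ is constant in time, $w_n\to w$ in $C_tH^{1/2}$. The integrated identity passes to the limit.
\end{proof}

\begin{lemma}\label{lem:ODE}
Let $\sj,\sg$ be continuous, nondecreasing, and locally piecewise $C^1$ on $[0,S)$, with $\sj(0)=1$ and $\sg(0)=0$. Suppose that, away from the break points,
\begin{equation}\label{eq:ODE}
\dot\sg=\tfrac{12}5\dot\sj^2+c_0\sk,\qquad\dot\sj^2\le C_0\sk,\qquad
\sg\le C_0+\tfrac{21}{20}\sj\dot\sj+\sk^{2/3},
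\end{equation}
where $\sk\ge1$ is a function and $c_0,C_0>0$. Then $S\le C_1$, and away from the break points $\sg\le C_1\sk$ and $\sj\le C_1\sk^{1/2}$. The constant $C_1\ge1$ depends only on $c_0$ and $C_0$.
\end{lemma}

\begin{proof}
We first show that $\sj\lesssim(1+\sg)^{5/11}$. Since $\dot\sj\lesssim\dot\sg$, the function $\sj$ is bounded while $\sg\le100C_0$. Afterwards, it suffices to show that $\sg\sj^{-11/5}$ is nondecreasing wherever it is less than a small constant $c$. If $\sk^{2/3}\le\sg/100$, then $\sj\dot\sj\ge\frac{14}{15}\sg$, and
\[
\dot\sg\ge\tfrac{12}5\cdot\tfrac{14}{15}\,\sg\dot\sj/\sj\ge\tfrac{11}5\,\sg\dot\sj/\sj.
\]
Otherwise $\dot\sg\gtrsim\sk^{1/2}\dot\sj\gtrsim\sg^{3/4}\dot\sj\ge c^{-1/4}\sg\dot\sj/\sj$, which suffices when $c$ is small.

Inserting this bound in \eqref{eq:ODE} gives $1+\sg\lesssim(1+\sg)^{5/11}\sk^{1/2}+\sk^{2/3}$. Hence $1+\sg\lesssim\sk^{11/12}$ and $\sj\lesssim\sk^{5/12}$. Finally, $\dot\sg\gtrsim(1+\sg)^{12/11}$ bounds $S$.
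\end{proof}

\subsection{Changing the frequency scale}
The energy $H_N$ is available when $\alpha_N$ is small, while \eqref{eq:H2} has a sign when $K_N$ dominates $|H_N|$. We choose $N(t)$ to meet both requirements.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
We define $N(t)$, estimate the jumps caused by its changes, and reduce the problem to Lemma~\ref{lem:ODE}.

The constants are chosen in the following order: a small absolute $\eps$, a large absolute $\Lambda$, a small $\delta<\eps^2/8$, and a large dyadic $N_1$ depending on $U_0$. Implicit constants without subscripts do not depend on these choices. We require that Lemma~\ref{lem:ramp} hold for $N\ge N_1$, and that
\begin{equation}\label{eq:N1}
K_N(0)<\delta N^3,\qquad|H_N(U_0)|\le\eps\delta N^3\qquad(N\ge N_1).
\end{equation}
Put $K_*=\delta N_1^3$, which can be taken as large as we wish.

\smallskip\noindent\emph{Excursions.} For $N\ge N_1$, an \emph{$N$-excursion} is a component of $\{t>0:K_N(t)>\delta N^3\}$ on which $\alpha_N$ attains the value $\eps$. By \eqref{eq:norms}, $\alpha_N<\eps/2$ wherever $K_N\le\delta N^3$. Thus every $N$-excursion contains an $N$-ramp, and $\alpha_N<\eps$ outside the $N$-excursions. By monotonicity in $N$, the closure of a $2N$-excursion lies in an $N$-excursion. A compact interval meets only finitely many excursions, because $N^{-3}K_N\to0$ uniformly on it and each $\alpha_N$ is uniformly continuous there.

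Fix an $N_1$-excursion $(t_1,t_2)$, where $t_2=\infty$ is allowed. For $t\in(t_1,t_2)$, let $N(t)$ be the least $N>N_1$ such that $t$ lies in no $N$-excursion. With $K(t)=K_{N(t)}(t)$, we have
\begin{equation}\label{eq:Kt}
\alpha_{N(t)}(t)<\eps,\qquad K(t)\ge\delta N(t)^3/8\ge K_*.
\end{equation}
The function $N(t)$ equals $2N_1$ near $t_1$, and also near $t_2$ if $t_2<\infty$. It jumps between $N$ and $2N$ at the endpoints of the $N$-excursions, and at such times
\begin{equation}\label{eq:atjump}
K_*\le K_N=\delta N^3\le K_{2N}\le\delta(2N)^3.
\end{equation}
An endpoint shared by two excursions counts as two jumps. We shall prove
\begin{equation}\label{eq:goal}
\int_{t_1}^{t_2}K\,dt\lesssim_{\eps,\Lambda}K_*^2.
\end{equation}
By Lemma~\ref{lem:ramp}, this bounds the scale of every excursion inside $(t_1,t_2)$, independently of that interval. For large $N$ there is then no $N$-excursion at all. Hence $\alpha_N(t)<\eps$ for all $t\ge0$, and the theorem follows.

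\smallskip\noindent\emph{The primitive.} Summing over $\lambda\in2^{\mathbb Z}$ gives
\[
\sum_\lambda\lambda^2\|\partial_x^{-1}P_{>\lambda}u(t_1)\|_{2N_1}^2\lesssim K_*.
\]
At most $C\Lambda^2\eps^{-2}$ terms exceed $\eps^2\Lambda^{-2}K_*$. We can therefore choose $\lambda\le\eps^2/K_*$ so that
\[
\tau:=\frac{\eps}{\Lambda\lambda}\sim_{\eps,\Lambda}K_*,\qquad
\|\partial_x^{-1}P_{>\lambda}u(t_1)\|_{2N_1}\le J_0:=\tau K_*^{1/2}.
\]
Set
\[
\begin{gathered}
f=P_{\le\lambda}u(t_1),\qquad w(t)=\partial_x^{-1}P_{>\lambda}u(t_1)+\int_{t_1}^tv\,ds,\\
J(t)=J_0+\int_{t_1}^t\|v\|_{N(s)}\,ds,\qquad\mathcal V(t)=dH_{N(t)}(U(t))[(0,w(t))].
\end{gathered}
\]
Then $w_x=u-f$, so $w\in C_tH^{1/2}$. Also $\|f\|_{H^2}^2\lesssim K_*$ and $\|\widehat f\|_1\lesssim\eps$. At a jump, \eqref{eq:atjump} gives $\|\jd w_x\|_N^2\lesssim K_N$.

Below, $t$ is not a jump time. An excursion that begins in $(t_1,t)$ either has ended before $t$ or contains $t$. There is one of the second kind for each $N_1<N<N(t)$. Those of the first kind contain disjoint ramps, on which $N(s)>N$. Lemma~\ref{lem:ramp} therefore gives
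\begin{equation}\label{eq:charge}
\sum_{\rm ended}N^3\lesssim\eps^{-2}\int_{t_1}^tK\,ds,\qquad
\sum_{\rm ended}N^{1/2}\lesssim\eps^{-1}J(t).
\end{equation}

Between jumps, the derivative of $\|w\|_{N(t)}$ is at most $J'$. At a jump, \eqref{eq:mu} gives
\[
\bigl|\|w\|_{2N}^2-\|w\|_N^2\bigr|\lesssim N^{-2}\|w_x\|_N^2\lesssim\delta N,
\]
so the norm changes by $O((\delta N)^{1/2})$. Use \eqref{eq:charge} for the ended excursions, and a geometric sum and \eqref{eq:Kt} for the others. For small $\delta$, we obtain
\begin{equation}\label{eq:w}
\|w(t)\|_{N(t)}\le(1+\eps)J(t)+CK(t)^{1/6}.
\end{equation}
Since $J'^2\lesssim K$, estimate \eqref{eq:H3} now yields
\begin{equation}\label{eq:Vupper}
|\mathcal V(t)|\le\tfrac{21}{20}JJ'+CK^{2/3},\qquad|\mathcal V(t_1+)|\lesssim\tau K_*.
\end{equation}

\smallskip\noindent\emph{Growth of the virial.} Assume that, on an initial part of $(t_1,t_2)$,
\begin{equation}\label{eq:boot}
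J\le\Lambda\tau K^{1/2}.
\end{equation}
This is true near $t_1$. By \eqref{eq:w}, it implies $\|w\|_{N(t)}\lesssim\Lambda\tau K^{1/2}$. Since $u=f+w_x$ and $\lambda\Lambda\tau=\eps$,
\[
\langle\jd u,\jd f\rangle_{N(t)}\ge\langle\jd w_x,\jd f\rangle_{N(t)}\ge-C\lambda\|w\|_{N(t)}K_*^{1/2}\ge-C\eps K.
\]
Moreover, $|H_{N(t)}|\le8\eps K$ by \eqref{eq:cons}, \eqref{eq:N1}, and \eqref{eq:Kt}. Lemma~\ref{lem:virial} and \eqref{eq:H2} show that, for small $\eps$ and an absolute $c_0>0$,
\begin{equation}\label{eq:Vlower}
\mathcal V'\ge\tfrac{12}5J'^2+2c_0K\qquad\text{between jumps}.
\end{equation}

At a jump between $N$ and $2N$, split $w$ at frequency $N$. By \eqref{eq:H3}, the part $P_{>N}w$ contributes at most $CN^{-2}\|v\|_N\|w_{xx}\|_N\lesssim N^{-2}K_N\le K_N^{1/2}$ to either virial. By \eqref{eq:mu}, the two pairings of $v$ with $P_{\le N}w$ differ by at most the same amount. By \eqref{eq:H4} and \eqref{eq:atjump}, the remaining terms are bounded by a constant times
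\[
\|\mathbf 1_{|\xi|\le N}\langle\xi\rangle\widehat w\|_1
\lesssim\|w\|_N^{1/2}\|w_x\|_N^{1/2}+\|\jd w_x\|_N\lesssim(\Lambda\tau K_N)^{1/2}.
\]
The jump of $\mathcal V$ is therefore
\[
\lesssim_{\eps,\Lambda}(K_*\,\delta N^3)^{1/2}\le\delta N^3.
\]
By \eqref{eq:charge}, the jumps from ended excursions total at most $c_0\int_{t_1}^tK$ when $\delta$ is small. The others total at most $C_{\eps,\Lambda}(K_*K(t))^{1/2}$. Integrating \eqref{eq:Vlower} and using \eqref{eq:Vupper}, we find
\begin{equation}\label{eq:G}
G(t):=\int_{t_1}^t\bigl(\tfrac{12}5J'^2+c_0K\bigr)ds
\le C\tau K_*+\tfrac{21}{20}JJ'+C_{\eps,\Lambda}K_*^{1/3}K^{2/3}.
\end{equation}

\smallskip\noindent\emph{Conclusion.} In the time variable $(t-t_1)/\tau$, put
\[
\sj=J/J_0,\qquad\sk=K/K_*,\qquad\sg=G/(\tau K_*).
\]
For large $N_1$, the number $\tau$ exceeds the constant $C_{\eps,\Lambda}$ in \eqref{eq:G}. Then \eqref{eq:ODE} holds with absolute constants, and Lemma~\ref{lem:ODE} gives $\sj\le C_1\sk^{1/2}$. Assumption \eqref{eq:boot} reads $\sj\le\Lambda\sk^{1/2}$, and $\sk$ changes by a factor of at most $8$ at a jump. With $\Lambda=10C_1$, a continuity argument extends \eqref{eq:boot} to all of $(t_1,t_2)$.

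Lemma~\ref{lem:ODE} now gives $t_2<\infty$. As $t\uparrow t_2$, the function $\sk$ tends to $K_{2N_1}(t_2)/K_*\le8$. Hence $G(t_2)\le8C_1\tau K_*$, which proves \eqref{eq:goal}.
\end{proof}

\section{Positive Jost solutions and necessity}\label{sec:Jost}
We show that a bounded global solution satisfies condition (d) of Lemma~\ref{lem:disc}. Its past supplies the positive function $Y_1$, and its future supplies $Z_3$.

\subsection{Positivity down to the first eigenvalue}
The matrix $\mathbf M$ differs from its value $\mathbf M_0$ at $U=0$ by a function in $L^2$. The eigenvalues of $\mathbf M_0$ are the roots of $\kappa^3-\kappa/4=z$. We use the following standard consequence of the roughness of exponential dichotomies \cite{Cop2}, valid because $\int_x^{x+1}|\mathbf M-\mathbf M_0|\to0$. Suppose that no root has real part $\sigma$. Then the solutions with $e^{-\sigma x}Y\in L^2(0,\infty)$ form a space that depends continuously on $z$. Its dimension is the number of roots with real part less than $\sigma$. For these solutions, $e^{-\sigma x}Y$ decays exponentially, and $Y/|Y|$ approaches the spectral subspace of $\mathbf M_0$ belonging to those roots. The mirror statement holds at $-\infty$.

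For $z>-z_*$, one root exceeds $\omega$ and the other two have real part less than $\omega$. Hence, up to a factor, there is exactly one nonzero $\psi_z\in\mathcal E_z(U)$ with $e^{-\omega x}\psi_z\in L^2(-\infty,0)$. We call it the \emph{Jost solution}. If $\Delta(z;U)=0$, then $e^{-\omega x}\psi_z\in L^2(\R)$. Since $\Delta(z;U)\ne0$ for large real $z$, we may define $\zeta(U)$ as its largest zero in $(-z_*,\infty)$, with $\zeta(U)=-z_*$ if there is none. This number is conserved.

\begin{lemma}\label{lem:positive}
Let $U$ be a global solution with $\sup_t\|U(t)\|_X\le R$. If $z\ge\zeta(U_0)$ and $z>-z_*$, then at every time the Jost solution can be chosen positive, and
\begin{equation}\label{eq:Harnack}
\|\psi_z\|_{L^2(x-1,x+1)}\le C\psi_z(x)\qquad(x\in\R).
\end{equation}
The constant depends only on $R$ and a bound for $|z|$.
\end{lemma}

\begin{proof}
We use a continuity argument in $z$. Let $\Sigma$ be the set of $z>-z_*$ for which $\psi_z$ can be chosen nonnegative at every time. It is relatively closed. It contains $z_k$ for all large $k$, because the Jost solution is then $\exp\int_0^xh$.

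\smallskip\noindent\emph{The bound on $\Sigma$.} Let $z\in\Sigma$, and fix $t$ and $x$. Evolve a nonnegative Jost solution from time $t-2$ by the heat propagator, and call the result $\psi(s)$. It is nonnegative, and by Lemma~\ref{lem:transport} it is a nonzero element of $\mathcal E_z(U(s))$. The weight $\varpi$ with slope $\omega$ on the left and $2\beta$ on the right shows that it remains a Jost solution.

Write $u=F'+P_{\le1}u$, where $F$ is bounded in $L^\infty_tL^4_x$. Since $F'\psi=(F\psi)'-F\psi'$, the heat equation has divergence form. Its first-order coefficients are bounded in $L^\infty_tL^4_x$, and its potential is bounded. The Harnack inequality for such equations \cite{AS} gives
\[
\sup_{|y-x|\le1}\psi(t-1,y)\le C_R\,\psi(t,x).
\]
By \eqref{eq:equiv}, the left side controls $\|e^{-2\beta|\cdot-x|}\psi(t-1)\|_2$. The propagator bound then controls the same norm at time $t$. This proves \eqref{eq:Harnack}, and with it strict positivity.

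\smallskip\noindent\emph{Openness.} Let $z\in\Sigma$ and $\Delta(z;U_0)\ne0$. By Lemma~\ref{lem:det}, the inverses $(L^\omega_{U(t)}-z')^{-1}:H^{-3/2}\to H^{3/2}$ are bounded uniformly in $t$, for $z'$ near $z$. Fix a time and a point. After a translation, which does not affect these bounds, the point is $x=0$. Normalize $\psi_z(0)=1$. Let $\vartheta$ be smooth, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. Then $\varphi=e^{-\omega x}\vartheta\psi_z\in H^{3/2}$, and
\[
\Psi=(L_U^\omega-z)\varphi=e^{-\omega x}[L_U,\vartheta]\psi_z
\]
is supported in $[1,2]$. By \eqref{eq:Harnack} and \eqref{eq:equiv}, $\|\Psi\|_{H^{-3/2}}\le C$. The resolvent identity gives
\[
\|\widetilde\varphi-\varphi\|_{H^{3/2}}\le C|z'-z|,\qquad\widetilde\varphi=(L_U^\omega-z')^{-1}\Psi.
\]
On $(-\infty,1)$, the function $e^{\omega x}\widetilde\varphi$ is a multiple of $\psi_{z'}$. It is nonzero at the origin when $|z'-z|$ is smaller than a constant independent of the time and the point. For these $z'$, the Jost solution never vanishes. Thus $z$ is interior to $\Sigma$.

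By connectedness, $\Sigma$ contains $(\zeta(U_0),\infty)$. By closedness, it also contains $\zeta(U_0)$ if $\zeta(U_0)>-z_*$.
\end{proof}

\subsection{Completion of the proofs}
We apply Lemma~\ref{lem:positive} to both $U(t)$ and $\bar U(-t)$, and compare the two ranges of $z$.

\begin{proposition}\label{prop:nec}
If the solution is global and bounded in $X$, then $L_{U_0}-z$ is disconjugate for some $z\in[-z_*,z_*]$.
\end{proposition}

\begin{proof}
Put $z_-=\zeta(U_0)$ and $z_+=-\zeta(\bar U_0)$. We show that $z_-\le z_+$, and then verify condition (d) at a point between them. For $z>-z_*$, let $Y^z$ be the vector of the Jost solution $\psi_z$ of $U_0$. For $z<z_*$, let $\phi_z$ be the Jost solution of $\bar U_0$ at $-z$, and let $Z^z$ be the dual solution with $Z^z_3=\phi_z$. Both vectors tend to zero at $-\infty$. Where they are defined, Lemma~\ref{lem:positive} gives $\psi_z>0$ for $z\ge z_-$ and $\phi_z>0$ for $z\le z_+$.

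Suppose that $z_->z_*$. Then $e^{-\omega x}\psi_{z_-}\in L^2(\R)$, and the two roots with real part less than $\omega$ are nonreal. Normalized translates of $Y^{z_-}$ toward $+\infty$ converge, along a subsequence, to a nonzero free solution belonging to those roots. Its first component oscillates, contrary to $\psi_{z_-}>0$. Hence $z_-\le z_*$, and likewise $z_+\ge-z_*$.

Suppose next that $z_+<z_-$. Then $z_-$ and $-z_+$ both exceed $-z_*$, so they are zeros of the respective determinants. For $|z|\le z_*$, the roots are real, and the middle root $\kappa_2(z)$ is odd and strictly decreasing. As $x\to+\infty$,
\[
|Y^{z_-}(x)|\,|Z^{z_+}(x)|\le\exp\bigl[(\kappa_2(z_-)-\kappa_2(z_+)+o(1))x\bigr]\longrightarrow0.
\]
Integrating \eqref{eq:Green} gives $(z_--z_+)\int\psi_{z_-}\phi_{z_+}dx=0$, which contradicts positivity. Thus $-z_*\le z_-\le z_+\le z_*$.

For $|z|<z_*$, the constant $Z^z\cdot Y^z$ vanishes, by the decay at $-\infty$. If such a $z$ lies in $[z_-,z_+]$, condition (d) holds. Otherwise $z_-=z_+=\pm z_*$, and by condition (e) we may assume that the sign is positive. Normalize $|Y^z(0)|=|Z^z(0)|=1$ and let $z\uparrow z_*$ along a subsequence. Then $Y^z\to\pm Y^{z_*}$, and $\psi_{z_*}>0$. Also $Z^z\to Z\ne0$, and $Z_3>0$ because \eqref{eq:Harnack} holds uniformly for $\phi_z$. Since $Z\cdot Y^{z_*}=0$, condition (d) holds at $z_*$.
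\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:bounded}, applied to $U(t)$ and $\bar U(-t)$, shows that (1) implies (2). Proposition~\ref{prop:nec} shows that (2) implies (3), and Proposition~\ref{prop:suff} that (3) implies (1). In particular, the parameter in the definition of $\mathcal C$ can be taken in $[-z_*,z_*]$. Compactness of this interval and Lemma~\ref{lem:disc} show that $\mathcal C$ is closed. The set is invariant by Proposition~\ref{prop:suff}. The group property, persistence of regularity, and continuous dependence follow from Proposition~\ref{prop:local}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rest}]
Theorem~\ref{thm:main} and \eqref{eq:form} show that \eqref{eq:Schr} is necessary. Conversely, assume \eqref{eq:Schr}. Convolution with a probability density preserves this inequality, and $\mathcal C$ is closed. We may therefore assume that $u_0$ is smooth. The equation $\varphi''+\frac14\mathfrak a\varphi=0$ then has solutions $\varphi_1>0$ and $\varphi_2$ with $\varphi_2/\varphi_1$ strictly increasing. The kernel of $L_{U_0}=\partial_x^3+\mathfrak a\partial_x+\frac12\mathfrak a'$ is spanned by $\varphi_1^2$, $\varphi_1\varphi_2$, and $\varphi_2^2$. Each nonzero element is $\varphi_1^2$ times a polynomial of degree at most two in $\varphi_2/\varphi_1$, so it has at most two zeros. Thus $U_0\in\mathcal C$. Finally, $\bar U_0=U_0$ gives $T_-=-T_+$.
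\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} D. G. Aronson and J. Serrin, Local behavior of solutions of quasilinear parabolic equations, \emph{Arch. Rational Mech. Anal.} 25 (1967).
\bibitem{BZ} L. V. Bogdanov and V. E. Zakharov, The Boussinesq equation revisited, \emph{Physica D} 165 (2002).
\bibitem{BS} J. L. Bona and R. L. Sachs, Global existence of smooth solutions and stability of solitary waves for a generalized Boussinesq equation, \emph{Comm. Math. Phys.} 118 (1988).
\bibitem{Caz} T. Cazenave, Uniform estimates for solutions of nonlinear Klein--Gordon equations, \emph{J. Funct. Anal.} 60 (1985).
\bibitem{CL} C. Charlier and J. Lenells, Miura transformation for the ``good'' Boussinesq equation, arXiv:2301.07620.
\bibitem{CS} M. Chen and M. Shan, Endpoint well-posedness for the Boussinesq equation, arXiv:2610.34793.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, Sharp global well-posedness for KdV and modified KdV on $\R$ and $\mathbb T$, \emph{J. Amer. Math. Soc.} 16 (2003).
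\bibitem{Cop1} W. A. Coppel, \emph{Disconjugacy}, Lecture Notes in Math. 220, Springer, 1971.
\bibitem{Cop2} W. A. Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.
\bibitem{DS} N. Dunford and J. T. Schwartz, \emph{Linear Operators, Part II}, Interscience, 1963.
\bibitem{FST} G. E. Falkovich, M. D. Spector, and S. K. Turitsyn, Destruction of stationary solutions and collapse in the nonlinear string equation, \emph{Phys. Lett. A} 99 (1983).
\bibitem{HG} B. Harrop-Griffiths, On the long wave limit of the good Boussinesq equation, arXiv:2610.24831.
\bibitem{KL} V. K. Kalantarov and O. A. Ladyzhenskaya, The occurrence of collapse for quasilinear equations of parabolic and hyperbolic types, \emph{J. Soviet Math.} 10 (1978).
\bibitem{KPST} T. Kappeler, P. Perry, M. Shubin, and P. Topalov, The Miura map on the line, \emph{Int. Math. Res. Not.} (2005).
\bibitem{Kar} S. Karlin, \emph{Total Positivity}, Stanford University Press, 1968.
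\bibitem{KVZ} R. Killip, M. Vi\c san, and X. Zhang, Low regularity conservation laws for integrable PDE, \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem{Kis} N. Kishimoto, Sharp local well-posedness for the ``good'' Boussinesq equation, \emph{J. Differential Equations} 254 (2013).
\bibitem{KT} H. Koch and D. Tataru, Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension, \emph{Duke Math. J.} 167 (2018).
\bibitem{Lev} H. A. Levine, Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$, \emph{Trans. Amer. Math. Soc.} 192 (1974).
\bibitem{LWZ} X. Li, J. Wang, and J. Zhang, Global dynamics of even solutions to the generalized Boussinesq equation, arXiv:2609.39356.
\bibitem{Lin} F. Linares, Global existence of small solutions for a generalized Boussinesq equation, \emph{J. Differential Equations} 106 (1993).
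\bibitem{Liu} Y. Liu, Instability and blow-up of solutions to a generalized Boussinesq equation, \emph{SIAM J. Math. Anal.} 26 (1995).
\bibitem{NPT} A. Nachman, P. Perry, and D. Tataru, Large data global well-posedness for the modified Novikov--Veselov system, arXiv:2511.21564.
\bibitem{Sa} R. L. Sachs, On the blow-up of certain solutions of the ``good'' Boussinesq equation, \emph{Appl. Anal.} 36 (1990).
\end{thebibliography}
\end{document}
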